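\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calK}{\mathcal K}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calR}{\mathcal R}
\newcommand{\calW}{\mathcal W}
\newcommand{\calX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
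\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Homogeneous rigidity for stationary products]{Homogeneous rigidity for stationary products in semi-simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove analogues of Ratner's measure classification and equidistribution theorems for products of a stationary sequence in a semi-simple Lie group, acting on a homogeneous space of an arbitrary Lie group. We assume a first moment, a simple Lyapunov spectrum, and that slowly growing vectors cannot be predicted from the past. No independence, Markov property or mixing is required.

The assumptions hold for integrable Zariski dense representations of the Apafic Gregs of Bader and Furman. For these systems the trajectory of every point almost surely equidistributes in its orbit closure, as in the theorem of Benoist and Quint for independent increments. We give applications to flat bundles over geodesic flows and to fractal measures on horocycles.
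\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T$ be an invertible ergodic measure preserving transformation of a standard probability space $(X,\calX,m)$. Let $G$ be a connected semi-simple real Lie group with finite center and without compact factors. A measurable map $F:X\to G$ generates a cocycle $(F_n)_{n\in\bbZ}$, with
\[
F_n(x)=F(T^{n-1}x)\cdots F(Tx)F(x)\qquad(n\ge1).
\]
We call $F$ \textbf{integrable} if $\log\|\Ad F\|\in L^1(X,m)$. The normalized Cartan projections of $F_n(x)$ then converge to a point $\Lambda$ of the closed Weyl chamber, the \textbf{Lyapunov spectrum} of $F$. It is \textbf{simple} if it lies in the open chamber.

The Lyapunov spectrum governs the linear actions of the products $F_n(x)$. Our subject is their action on homogeneous spaces. Throughout the paper we fix a second countable real Lie group $H$, a continuous homomorphism $G\to H$ and a discrete subgroup $\Delta<H$, and we put
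\[
Y=H/\Delta,\qquad S:X\times Y\to X\times Y,\quad S(x,y)=(Tx,F(x)y).
\]
Nothing is assumed about the position of $G$ in $H$. Thus $Y$ may have many invariant homogeneous subspaces, and $G$ may have a large centralizer in $H$. We denote the identity component of this centralizer by $C$.

We ask how the trajectory $F_n(x)y$ of a \emph{prescribed} point $y$ is distributed. Given probability measures $\lambda^x$ on $X\times Y$, we say that the trajectory of $y$ \textbf{equidistributes} to $\lambda^x$ if, for each $\Phi\in L^1(X,C_0(Y))$,
\[
\lim_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\Phi(S^n(x,y))=\int\Phi\dd\lambda^x\qquad\text{for a.e. }x.
\]
For constant diagonalizable $F$ the trajectory can be very irregular. For independent Zariski dense increments it equidistributes in a homogeneous subspace, by the work of Benoist and Quint. We show that this rigidity does not depend on independence.

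\subsection{Statement of the main results}
We begin with the systems introduced by Bader and Furman \cite{BF}, in the case of countable groups.

\begin{defn}
Let $\Gamma$ be a countable group. A \textbf{Greg} on $\Gamma$ consists of $(X,\calX,m,T)$ and a measurable map $w:X\to\Gamma$ whose translates $w\circ T^n$ generate $\calX$. Give $X\times\Gamma$ the product of $m$ and a fully supported probability measure, and identify $(x,g)$ with the path $\gamma_n=w_n(x)g^{-1}$. The shift invariant functions of $(\gamma_n)_{n\ge0}$ define a factor $E_+$, the \textbf{ideal future}. Those of $(\gamma_n)_{n\le0}$ define the \textbf{ideal past} $E_-$. The Greg is \textbf{Apafic} if the joint law on $E_+\times E_-$ is equivalent to the product of its marginals.
\end{defn}

Suppose that the Greg is Apafic, that $\rho:\Gamma\to G$ has Zariski dense image and that $F=\rho\circ w$ is integrable. The main theorem of \cite{BF} says that $F$ has simple spectrum. Under the same hypotheses we determine all its trajectories on $Y$. For a closed connected subgroup $L<H$, call a probability measure on $Y$ \textbf{$L$-homogeneous} if it is the average of the $L$-invariant probability measures on finitely many distinct closed $L$-orbits.

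\begin{mthm}\label{T:A}
Consider an Apafic Greg on a countable group $\Gamma$, and a Zariski dense representation $\rho:\Gamma\to G$ such that $F=\rho\circ w$ is integrable. Assume that $\Delta$ is a lattice. Then for every $y\in Y$ the set $\overline{\rho(\Gamma)y}$ is the support of a $\Gamma$-invariant $L$-homogeneous measure $\nu^y$, for some $L$ normalized by $G$, and the trajectory of $y$ equidistributes to $m\times\nu^y$.
\end{mthm}

We deduce this from two theorems in which the past and the future need not be independent in any sense.

\begin{defn}\label{D:unpred}
A \textbf{past} is a $\sigma$-algebra $\calP\subset\calX$ such that the $\sigma$-algebras $\calP_n=T^{-n}\calP$ increase to $\calX$. Let $m_x$ be the conditional measures of $m$ given $\calP$. For an irreducible finite dimensional real representation $V$ of $G$, let $V^<(x)$ be the space of vectors whose exponential growth rate under $F_n(x)$ is smaller than the top exponent of $V$.

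An integrable $\calP_1$-measurable map $F:X\to G$ is \textbf{unpredictable} if its spectrum is simple and, for every such $V$ and a.e. $x$,
\[
m_x\{x': v\in V^<(x')\}=0\qquad\text{for all }v\in V\setminus\{0\}.
\]
\end{defn}

For $G=\SL_2(\bbR)$ this says that the exponent is positive and that the law of the stable direction, given the past, has no atoms. The cocycles of Theorem~\ref{T:A} are unpredictable (Proposition~\ref{P:apafic}).

Adapting a term from \cite{BF}, we call an $S$-invariant probability measure
\[
\lambda=\int_X\delta_x\times\nu_x\dd m(x)
\]
\textbf{past oriented} if $x\mapsto\nu_x$ is $\calP$-measurable. These measures take the place of stationary measures. We denote the set of ergodic ones by $\calE$, and write $Y_\lambda(x)=\supp\nu_x$.

\begin{mthm}[Measure classification]\label{T:B}
Let $F$ be unpredictable and let $\Delta<H$ be any discrete subgroup. For every $\lambda\in\calE$ there is a closed connected subgroup $L<H$, normalized by $G$, such that $\nu_x$ is $L$-homogeneous for a.e. $x$.
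\end{mthm}

We call $\dim L$ the \textbf{dimension} of $\lambda$. The group $L$ does not depend on $x$, but the orbits do in general. Indeed, any $\lambda\in\calE$ can serve as a new base, with $y$ added to the past. Over this base $F$ is still unpredictable, and the Dirac measures $\delta_y$ are the fibers of a past oriented measure.

\begin{mthm}[Equidistribution]\label{T:C}
Let $F$ be unpredictable and let $\Delta<H$ be a lattice.
\begin{enumerate}
\item The group $C$ has countably many orbits on $\calE$.
\item For every $y\in Y$ and a.e. $x$, among the measures $\lambda\in\calE$ with $y\in Y_\lambda(x)$ there is exactly one of least dimension, $\lambda^{x,y}$. The trajectory of $y$ equidistributes to $\lambda^{x,y}$.
\end{enumerate}
\end{mthm}

Part (1) lets us define the sets $Y_\lambda(x)$ for all $\lambda$ on one conull set of $x$; see \S\ref{s:C}. By part (2), the statistics of the future of a trajectory are determined by the past. The Apafi condition then forces them to be constant, and this gives Theorem~\ref{T:A}.

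\subsection{Flat bundles over geodesic flows}
Let $\Sigma$ be a closed negatively curved manifold and let $\rho:\pi_1(\Sigma)\to G$ be a representation. The geodesic flow $\phi^t$ lifts to the flat bundle $\pi_1(\Sigma)\backslash(T^1\wt\Sigma\times Y)$ by $\phi^t[v,y]=[\phi^tv,y]$.

\begin{theorem}\label{T:geo}
Let $\rho$ be Zariski dense, let $\Delta$ be a lattice, and let $\wt\mu$ be the lift to $T^1\wt\Sigma$ of a Gibbs measure. For every $y\in Y$ and $\wt\mu$-a.e. $v$, the forward orbit of $[v,y]$ equidistributes to the probability measure induced by $\wt\mu\times\nu^y$.
\end{theorem}

\subsection{Fractal measures on horocycles}
In the next example there is no product structure, and the cocycle is not Zariski dense. In $\SL_2(\bbR)$ put
\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]

\begin{theorem}\label{T:horo}
Let $G=\SL_2(\bbR)$ and let $\Delta<H$ be a lattice. Let $b\ge2$ be an integer and let $\mu$ be an ergodic invariant probability measure of positive entropy for $s\mapsto bs \bmod 1$ on $[0,1)$. Then for every $y\in Y$ and $\mu$-a.e. $s$, the ray $(a_tu_sy)_{t\ge0}$ equidistributes to the homogeneous measure on $\overline{Gy}$.
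\end{theorem}

For Lebesgue measure this is contained in a theorem of Shi \cite{Shi}. For Bernoulli measures see Simmons--Weiss \cite{SW} and Prohaska--Sert--Shi \cite{PSS}.

\subsection{Some background and context}
Stationary measures were classified on tori by Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM}, and on tori and quotients of simple groups by Benoist--Quint \cite{BQ1}. Benoist and Quint then treated a general ambient group \cite{BQ2,BQ3}. This case is considerably harder. The Lie algebra of $H$ splits into representations that grow at different random rates, and these are controlled in \cite{BQ2} by a local limit theorem. Eskin--Lindenstrauss \cite{EL} avoided the local limit theorem using ideas of Eskin--Mirzakhani \cite{EM}. Their work and that of B\'enard--de Saxc\'e \cite{BdS} reduced the moment condition to a first moment. Laws that are not Zariski dense are studied in \cite{SW,PSS}, and effective results are proved in \cite{BH}.

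All these results concern independent increments. Prohaska--Sert \cite{PS} and Gekhtman--Taylor--Tiozzo \cite{GTT} reached Markov chains, by cutting trajectories into independent excursions. In the smooth category, Brown--Rodriguez Hertz \cite{BRH} treat skew products with surface fibers over general bases, and \cite{BEFR} obtains extra invariance for generalized $u$-Gibbs states. We know of no earlier classification or equidistribution theorem for arbitrary $G\to H$ and a general stationary process.

Our proof borrows a good deal. The exponential drift and the use of reversed martingales come from \cite{BQ1}. Stopping two branches when they have expanded equally, selecting times by a Lipschitz estimate, and the idea of synchronized exponents come from \cite{EM,EL}. The height function of \S\ref{s:escape} is that of \cite{BQrec}, which builds on \cite{EMa}. Its additive use under a first moment follows \cite{BdS}.

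Two points need different arguments here. One is the comparison of growth rates along two futures of the same past, for a process with no limit theorems. Lemma~\ref{L:dichotomy} does this for any stationary process, and its conclusion holds for all branching times at once. The other is that the sets $Y_\lambda(x)$ are only measurable in $x$, so they cannot be enumerated algebraically. We enumerate them by an isolation argument in the spirit of Mozes--Shah \cite{MS}.

\subsection{Organization of the paper}
Section~\ref{s:prelim} fixes notation and states the results we quote. Section~\ref{s:unpred} develops the basic properties of unpredictable cocycles. Section~\ref{s:drift} contains the drift argument, and Section~\ref{s:rec} the recurrence estimates. Theorems~\ref{T:A}, \ref{T:B} and \ref{T:C} are proved in Section~\ref{s:proofs}, and Theorems~\ref{T:geo} and \ref{T:horo} in Section~\ref{s:examples}.

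\section{Preliminaries}\label{s:prelim}

\subsection{Pasts and initial laws}
We realize $\calP$ by a standard quotient $X_-$ of $X$, and take $\calP$-measurable maps to be Borel maps on $X_-$. Write
\[
Z=X\times Y,\quad z=(x,y),\quad y_n=F_n(x)y,\quad \calF_n=\calP_n\otimes\operatorname{Borel}(Y).
\]
An \textbf{initial law} is a probability measure $\lambda=\int\delta_x\times\nu_x\dd m$ with $\calP$-measurable $\nu_x$. It need not be invariant; $m\times\delta_y$ is an example. A measure $\lambda$ that projects to $m$ is an initial law if and only if
\begin{equation}\label{e:past}
\int\varphi(x)\psi(y)\dd\lambda=\int\bbE(\varphi\mid\calP)(x)\,\psi(y)\dd\lambda
\end{equation}
for $\varphi$ and $\psi$ in dense subsets of $L^1(X,m)$ and $C_0(Y)$.

Under an initial law, for $n\ge0$, the point $y_n$ is $\calF_n$-measurable, and the law of $T^nx$ given $\calF_n$ is $m_{T^nx}$. We use the martingale law of large numbers in the following form. If $N$ is fixed and the variables $\xi_n$ are uniformly bounded and $\calF_{n+N}$-measurable, then almost surely
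\begin{equation}\label{e:lln}
\lim_{k\to\infty}\frac1k\sum_{n<k}\big(\xi_n-\bbE(\xi_n\mid\calF_n)\big)=0.
\end{equation}

\begin{lemma}\label{L:components}
Almost every ergodic component of a past oriented measure is past oriented.
\end{lemma}

\begin{proof}
If $f$ is bounded and $\calF_k$-measurable, then $f\circ S^{-n}$ is $\calF_0$-measurable for $n\ge k$. Such $f$ are dense in $L^2(\lambda)$, so by the mean ergodic theorem every invariant set is $\calF_0$-measurable modulo $\lambda$. Hence \eqref{e:past} holds for the restriction of $\lambda$ to any invariant set, and therefore for almost every component. The components project to $m$ because $m$ is ergodic.
\end{proof}

\subsection{Representations of $G$}
Let $K<G$ be a maximal compact subgroup and let $P=MAN$ be a minimal parabolic subgroup, with $\fa=\operatorname{Lie}A$. We give each finite dimensional real representation $V$ of $G$ an inner product for which $K$ is orthogonal and $\fa$ is symmetric. There is an orthogonal decomposition $V=\bigoplus_\chi V_\chi$, where $V_\chi$ is the sum of the irreducible subrepresentations of highest restricted weight $\chi$. We write $v=\sum v_\chi$.

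As $G$ has no compact factors, $V_0$ is the space of fixed vectors. Each $\chi\ne0$ is positive on the open chamber. If $\omega\ne\chi$ is a weight of $V_\chi$, then $\chi-\omega$ is a non-empty sum of simple roots. We denote by $\pi$ the orthogonal projection onto the $N$-fixed vectors. On $V_\chi$ it is the projection onto the weight space of $\chi$.

\subsection{Ratner's theorems}
For $y\in Y$, let $\calR(y)$ be the set of closed connected subgroups $L<H$ with the following property: $Ly$ carries an $L$-invariant probability measure, and this measure is ergodic under the group generated by the $\Ad$-unipotent one-parameter subgroups of $L$. We use the following results of \cite{Ra1,Ra2}.
\begin{itemize}
\item[(R1)] A probability measure on $Y$ that is invariant and ergodic under a connected $\Ad$-unipotent subgroup $Q$ is the invariant measure on an orbit $Ly$, with $Q<L\in\calR(y)$.
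\item[(R2)] If $\Delta$ is a lattice and $Q$ is generated by $\Ad$-unipotent one-parameter subgroups, then $\overline{Qy}=Ly$ with $Q<L\in\calR(y)$.
\item[(R3)] The set $\calR(y)$ is countable.
\end{itemize}
Recall also that an orbit of a closed subgroup that carries a finite invariant measure is closed \cite[Theorem 1.13]{Rag}.

\subsection{Leafwise measures}\label{s:leaf}
Let $U$ be a simply connected nilpotent Lie group with a locally injective homomorphism to $H$, and let $\nu$ be a probability measure on $Y$. The \textbf{leafwise measure} $\sigma(y)$ is a Radon measure on $U$, defined up to a scalar, whose support contains the identity. Through the map $u\mapsto uy$ it describes the conditional measures of $\nu$ on pieces of $U$-orbits; see \cite[\S4.1]{BQ1}. The construction is measurable in parameters, and natural under elements of $H$ that normalize $U$. On a conull set, $\sigma(y)$ is proportional to the right translate of $\sigma(uy)$ by $u$.

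Let $Q(y)$ be the closed group of those $u\in U$ whose right translation preserves $\sigma(y)$ up to a scalar. On the same conull set we have $Q(uy)=uQ(y)u^{-1}$, and
\begin{equation}\label{e:leaf}
\sigma(uy)=\sigma(y)\quad\Longrightarrow\quad u\in Q(y).
\end{equation}
The next lemma is a form of \cite[Proposition 4.3]{BQ1}.

\begin{lemma}\label{L:leaf}
Suppose that for a.e. $y$ the group $Q(y)$ is connected and preserves $\sigma(y)$ exactly. Then the conditional measure of $\nu$ given $Q(y)=Q$ is almost surely $Q$-invariant.
\end{lemma}

\begin{proof}
Let $\xi(Q)\in\operatorname{Lie}Q$ be a bounded Borel function of $Q$, and let $f\in C_c^\infty(Y)$ be supported in a flow box for $U$. On the plaque through a typical point $y_0$, the conditional measure is an integral of Haar measures on cosets $uQ(y_0)$. On such a coset $Q(\cdot)$ equals $uQ(y_0)u^{-1}$, and this group preserves the Haar measure of the coset. Hence $\int(\xi(Q(y))f)(y)\dd\nu(y)=0$. A partition of unity extends this to all $f\in C_c^\infty(Y)$. Since $\xi$ is arbitrary, almost every conditional measure is annihilated by $\operatorname{Lie}Q$.
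\end{proof}

\section{Unpredictable cocycles}\label{s:unpred}

\subsection{Apafic Gregs}
The following proposition is a time reversed, linear version of the genericity of stationary maps in \cite[\S5]{BF}. The proof uses Furstenberg's argument of maximal mass.

\begin{prop}\label{P:apafic}
In the setting of Theorem~\ref{T:A}, let $\calP$ be generated by the maps $w\circ T^{-n}$, $n\ge1$. Then $F=\rho\circ w$ is unpredictable.
\end{prop}

\begin{proof}
The spectrum is simple by \cite{BF}. Fix an irreducible $V$. For a subspace $W\subset V$ put $f(x,W)=m_x\{x':W\subset V^<(x')\}$; this is upper semi-continuous in $W$. Suppose that the condition of Definition~\ref{D:unpred} fails. Let $e\ge1$ be the largest integer for which $f^*(x)=\max_{\dim W=e}f(x,W)$ is not a.e. zero. Distinct subspaces of dimension $e$ define $m_x$-essentially disjoint events. So the set $\calW(x)$ of maximizers is finite whenever $f^*(x)>0$.

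Conditioning on $\calP_1$ gives
\[
f(x,W)=\int f(Tx',F(x')W)\dd m_x(x').
\]
Hence $f^*\le\bbE(f^*\circ T\mid\calP)$. Comparing integrals gives equality, and comparing $L^2$-norms then gives $f^*\circ T=f^*$. Thus $f^*$ is a positive constant, and $F(x)\calW(x)\subset\calW(Tx)$. As $T$ preserves $m$, the two sets have the same cardinality and are equal. The event that $V^<(x)$ contains a member of $\calW(x)$ is therefore invariant. It has positive measure, so it is conull.

The maps $(x,g)\mapsto\rho(g)V^<(x)$ and $(x,g)\mapsto\rho(g)\calW(x)$ are shift invariant, and they factor through $E_+$ and $E_-$ respectively. By the Apafi condition and Fubini's theorem, there are a finite family $\calW$ of non-zero subspaces and a proper subspace $V'$ such that $\rho(g)V'$ contains a member of $\calW$ for every $g\in\Gamma$. By Zariski density the same holds for $gV'$, for every $g\in G$. Since $G$ is connected, a single member of $\calW$ lies in all the spaces $gV'$. This contradicts irreducibility.
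\end{proof}

From here to the end of Section~\ref{s:proofs}, $F$ is unpredictable.

\subsection{Triangular form}
We write $\theta_n$ and $D_n$ for the cocycles generated by maps $\theta$ and $D$.

\begin{lemma}\label{L:triangular}
There is a $\calP$-measurable map $g:X\to G$ such that $F'(x)=g(Tx)F(x)g(x)^{-1}$ satisfies
\begin{equation}\label{e:triangular}
F'_n(x)=u(T^nx)^{-1}D_n(x)u(x),\qquad u(x)\in N,\quad D(x)\in M\exp\theta(x).
\end{equation}
Here $\theta:X\to\fa$ is integrable and $\calP_1$-measurable, its mean is $\Lambda$, and for some $\eta>0$ we have $\alpha(\theta(x))\ge\eta$ for all simple roots $\alpha$. Moreover, for every representation $V$, every $\chi\ne0$ and a.e. $x$, uniformly over unit vectors $v\in V_\chi$,
\begin{align}
m_x\{x':|\pi u(x')v|<\epsilon\}&\to0\qquad(\epsilon\to0),\label{e:angle}\\
m_x\{x':|F_n(x')v|<e^{n\chi(\Lambda)/2}\}&\to0\qquad(n\to\infty).\label{e:expand}
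\end{align}
\end{lemma}

\begin{proof}
As the spectrum is simple, Oseledets' theorem gives an equivariant unstable flag $X\to G/P$, along which the Iwasawa cocycle has mean $\Lambda$. The flag depends only on the maps $F\circ T^{-n}$, $n\ge1$. So after a $\calP$-measurable $K$-valued conjugation, $F$ takes values in $P$, and its $MA$-component $D(x)\in M\exp\theta(x)$ has $\int\theta\dd m=\Lambda$.

Put $u_n=D_n^{-1}F_n\in N$. Then $u_{n+1}u_n^{-1}=D_n^{-1}(u_1\circ T^n)D_n$ tends to the identity exponentially fast. So $u_n$ converges to a map $u$ satisfying \eqref{e:triangular}.

Let $V$ be irreducible. If $\pi u(x)v=0$ then $v\in V^<(x)$, as one sees from \eqref{e:triangular} along times at which $u(T^nx)$ is bounded. Hence, for any $V$ and any non-zero $v\in V_\chi$, we have $\pi u(x')v\ne0$ for $m_x$-a.e. $x'$. Compactness of the unit sphere gives \eqref{e:angle}. Then \eqref{e:expand} follows from $|F_nv|\ge e^{\chi(\theta_n)}|\pi u_nv|$.

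It remains to make $\theta$ positive, as in \cite[Lemme 2.1]{BQ1}. Take $0<\eta<\min_\alpha\alpha(\Lambda)$, and define a $\calP$-measurable map $h:X\to\fa$ by
\[
\alpha(h(x))=\sup_{n\ge0}\sum_{j=1}^n\big(\eta-\alpha(\theta(T^{-j}x))\big).
\]
Then $\alpha(\theta+h\circ T-h)=\max(\eta,\alpha(\theta)-\alpha(h))$, which lies between $\eta$ and $\max(\eta,\alpha(\theta))$. So $\theta+h\circ T-h$ is integrable, and being cohomologous to $\theta$ it has mean $\Lambda$. Conjugating by $\exp h$ preserves \eqref{e:triangular} and \eqref{e:angle}.
\end{proof}

\begin{lemma}\label{L:linear}
Let $\lambda$ be past oriented and let $V$ be a representation of $G$. If $p:Z\to V/\pm1$ is $\calF_0$-measurable and $p(Sz)=F(x)p(z)$, then $p(z)$ is fixed by $G$ for a.e. $z$.
\end{lemma}

\begin{proof}
Where $p(z)$ is not fixed, unpredictability gives $|p(S^nz)|\to\infty$ almost surely. By Poincar\'e recurrence this happens on a null set.
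\end{proof}

\subsection{Resampling the future}\label{s:resample}
Assume that $F$ has the form \eqref{e:triangular}. Fix $\lambda\in\calE$ and a non-zero highest weight $\chi$. We regard $\chi(\theta_n(x))$ as the \emph{level} reached at time $n$. For $r\in\bbR$ let $n(x,r)$ be the least $n\in\bbZ$ with $\chi(\theta_n(x))\ge r$. Put
\[
\wh Z=\{(z,t):0\le t<\chi(\theta(T^{-1}x))\},\qquad
z[r]=\big(S^nz,\ \chi(\theta_n(x))-r\big),\quad n=n(x,r).
\]
The maps $z[r]\mapsto z[r+\ell]$ form the suspension flow on $\wh Z$. It preserves the normalized restriction of $\lambda\times\operatorname{Leb}$, and it is ergodic.

Let $\calQ_0$ be the $\sigma$-algebra on $\wh Z$ generated by $\calF_0$ and $t$. For $\ell\ge0$ let $\calQ_\ell$ be its pull-back under the time $-\ell$ map. The backward flow uses only the past, so $\calQ_\ell$ decreases with $\ell$. The conditional measure $\kappa_\ell^q$ given $\calQ_\ell$, at the point $q=z[r]$, is obtained as follows:
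\begin{equation}\label{e:resample}
\begin{gathered}
\text{go back to the time }s=n(x,r-\ell),\text{ choose }x'\text{ with law }m_{T^sx},\\
\text{and take the point }(x',y_s)[r-\chi(\theta_s(x))].
\end{gathered}
\end{equation}
In words, we give the trajectory a new future from time $s$ on, and stop it at the old level $r$.

Let $\chi'$ be a second highest weight. Its increment along the resampled segment is the function
\[
\zeta_\ell(q)=\chi'\big(\theta_{n(x,r)}(x)-\theta_s(x)\big).
\]
For $\ell'\ge\ell$ the difference $\zeta_{\ell'}-\zeta_\ell$ is $\calQ_\ell$-measurable. All these objects depend on $\ell$ only through $s$. So statements proved almost surely for rational $\ell$ hold for all $\ell$.

The next lemma says that along two futures stopped at the same level, the increments of $\chi'$ either differ by a boundary term or are spread out.

\begin{lemma}\label{L:dichotomy}
There is a measurable function $\beta:\wh Z\to\bbR\cup\{\infty\}$ such that for a.e. $q$:
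\begin{enumerate}
\item If $\beta(q)<\infty$, then for all $\ell$ and $\kappa_\ell^q$-a.e. $q'$,
\[
\zeta_\ell(q')-\zeta_\ell(q)=\beta(q')-\beta(q).
\]
\item If $\beta(q)=\infty$, then $c_\ell(q):=\sup_{b\in\bbR}\kappa^q_\ell\{b\le\zeta_\ell\le b+1\}$ tends to $0$ as $\ell\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $L^2(\wh Z\times\bbR)$ consider the closed subspace of functions $g(q,b-\zeta_\ell(q))$, where $g$ is $\calQ_\ell$-measurable in the first variable. These subspaces decrease with $\ell$. The projection of $1_{[-1,1]}(b)$ to the subspace with index $\ell$ is
\[
f_\ell(q,b)=\kappa_\ell^q\{q':|b-\zeta_\ell(q)+\zeta_\ell(q')|\le1\}.
\]
Hence $f_\ell$ converges in $L^2$ to a function $f$ that lies in all the subspaces. Let $\beta(q)$ be the least median of the finite measure $f(q,b)^2\dd b$, and let $\beta(q)=\infty$ if this measure is zero. Then $\beta-\zeta_\ell$ is $\calQ_\ell$-measurable for every $\ell$, which is (1).

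We have $\int f_\ell(q,b)^2\dd b\ge c_\ell(q)^2$, so $c_\ell\to0$ in measure on $\{\beta=\infty\}$. For $\ell'\ge\ell$ we have $c_{\ell'}\le\bbE(c_\ell\mid\calQ_{\ell'})$, because $\zeta_{\ell'}-\zeta_\ell$ is $\calQ_\ell$-measurable. Thus $(c_\ell)$ is a bounded reversed submartingale and converges almost everywhere. This gives (2).
\end{proof}

\section{The drift}\label{s:drift}

This section proves the following proposition.

\begin{prop}\label{P:drift}
Let $\lambda\in\calE$, and suppose that $\nu_x(Cy)=0$ for a.e. $(x,y)$. Then there is a non-trivial closed connected subgroup $L<H$, normalized by $G$, such that $\nu_x$ is $L$-invariant and $L\in\calR(y)$ for a.e. $(x,y)$.
\end{prop}

Replacing $\nu_x$ by $g(x)\nu_x$, with $g$ as in Lemma~\ref{L:triangular}, affects neither this statement nor the conclusion of Lemma~\ref{L:linear}. So we assume that $F$ has the form \eqref{e:triangular}.

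\subsection{Setting up}
Decompose the Lie algebra of $H$ under $G$ as
\[
\fh=\fc\oplus\fh_{\chi_1}\oplus\dots\oplus\fh_{\chi_d},\qquad \fc=\operatorname{Lie}C,
\]
and write $v^i=v_{\chi_i}$. The hypothesis forces $d\ge1$. Put $\fu_i=\pi\fh_{\chi_i}$ and $\fu=\bigoplus\fu_i$. The $N$-fixed vectors form the subalgebra $\fc\oplus\fu$, and $\fu$ is an ideal of it that consists of $\operatorname{ad}$-nilpotent elements of $\fh$.

For $I\subset\{1,\dots,d\}$ let $U_I$ be the simply connected group whose Lie algebra is generated by the spaces $\fu_i$, $i\in I$. Let $U$ be the group corresponding to $\fu$. The element $F(x)$ acts on $U_I$ as $D(x)$ does, and this action is uniformly expanding. Let $\sigma_I(z)$ be the leafwise measure of $\nu_x$ at $y$ along $U_I$, and let $Q_I(z)$ be its stabilizer, as in \S\ref{s:leaf}. The map $\sigma_I$ is $\calF_0$-measurable, and
\begin{equation}\label{e:equiv}
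\sigma_I(Sz)=D(x)_*\sigma_I(z).
\end{equation}

\begin{lemma}\label{L:UC}
For a.e. $(x,y)$ we have $\nu_x(UCy)=0$.
\end{lemma}

\begin{proof}
Otherwise there are compact sets $B_U\subset U$, $B_C\subset C$ and $\delta>0$ such that $\Omega=\{z:\nu_x(B_UB_Cy)\ge\delta\}$ has positive measure. For every neighborhood $O$ of the identity in $U$, the set $\{z:\nu_x(OB_Cy)\ge\delta\}$ contains $S^{-n}\Omega$ for large $n$. Shrinking $O$, we get $\nu_x(B_Cy)\ge\delta$ on a set of measure at least $\lambda(\Omega)$. This contradicts the hypothesis.
\end{proof}

\subsection{Extra invariance}

\begin{lemma}\label{L:extra}
For some $I$ the group $Q_I(z)$ is non-trivial for a.e. $z$.
\end{lemma}

\begin{proof}
Suppose not. By ergodicity there is an $S$-invariant conull set $Z_0$ on which all the groups $Q_I$ are trivial and \eqref{e:leaf} and \eqref{e:equiv} hold.

\smallskip
\emph{Step 1: good sets.}
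By \eqref{e:angle} there are $B>0$ and $X_0\subset X$ with $m(X_0)>1/2$ such that $u$ is bounded on $X_0$ and the following holds. For $x\in X_0$ and any $v\in\fh$, the inequalities
\begin{equation}\label{e:E1}
\|\Ad u(x')\|\le B,\qquad |\pi\Ad u(x')v^j|\ge|v^j|/B\quad(1\le j\le d)
\end{equation}
hold with $m_x$-probability at least $3/4$.

Let $B_0$ be the maximum of $(\chi_i-\omega)(\Lambda)$ over all $i$ and all weights $\omega$ of $\fh_{\chi_i}$. Put $\epsilon=\eta/(10dB_0)$. Denote by $\wh Z_i$, $n_i(x,r)$ and $z[r]_i$ the objects of \S\ref{s:resample} for $\chi=\chi_i$. For $j\ne i$ let $\beta_{ij}$ be given by Lemma~\ref{L:dichotomy} with $\chi'=\chi_j$.

Fix a Polish topology on $X$. By the theorems of Lusin and Egorov there are compact sets $\calK\subset Z_0$, of measure arbitrarily close to $1$, on which $u$ and all the $\sigma_I$ are continuous and
\begin{equation}\label{e:backward}
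|\theta_{-n}(x)+n\Lambda|\le\epsilon_nn\qquad(n\ge1)
\end{equation}
for some sequence $\epsilon_n\to0$. Let $\calK_i$ be the set of points of $\wh Z_i$ above $\calK$ at which each $\beta_{ij}$ is either infinite or bounded by a large constant. By the maximal inequality for reversed martingales and Egorov's theorem, we can choose $\calK$ and this constant so that there are sets $\Omega_i\subset\calK_i$, of measure greater than $1-\epsilon$, with two properties:
\begin{itemize}
\item $\kappa_\ell^q(\calK_i)\ge1-1/(10d)$ for all $q\in\Omega_i$ and all $\ell$;
\item the conclusions of Lemma~\ref{L:dichotomy} hold on $\Omega_i$ for each $j\neq i$, with uniform convergence in (2).
\end{itemize}

\smallskip
\emph{Step 2: nearby points.}
Let $Z_1$ be a set of positive measure on which, for each $i$, the proportion of $r\in[-R,0]$ with $z[r]_i\in\Omega_i$ converges uniformly to the measure of $\Omega_i$ as $R\to\infty$. Fix a typical point $z=(x,y)\in Z_1$. In particular $x$ satisfies the backward ergodic theorem for $\theta$ and for $X_0$. By Lemma~\ref{L:UC} there is a sequence of points
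\[
\bar z=(x,\bar y)\in Z_1,\qquad \bar y=\exp(v)y,\qquad v\to0,\qquad v\notin\fc\oplus\fu.
\]
We suppress the index of the sequence and pass to subsequences freely. All limits below are along this sequence, and all bounds are uniform along it. At time $s$ the two trajectories differ by $v_s=\Ad F_s(x)v$. The $\fc$-component of $v_s$ does not depend on $s$ and tends to $0$.

Let $w=\Ad u(x)v$, and let $w^{i,\omega}$ be the component of $w^i$ of weight $\omega$. Put
\[
R=\min\{-\log|w^{i,\omega}|:\ 1\le i\le d,\ \omega\ne\chi_i\}.
\]
This is finite because $w\notin\fc\oplus\fu$, and it tends to infinity. We may assume that $-\log|w^{i,\omega}|/R\to b_{i,\omega}\in[1,\infty]$ for $\omega\ne\chi_i$. Define
\[
r_i(s)=\min_{\omega\ne\chi_i}\big((\chi_i-\omega)(\theta_s(x))-\log|w^{i,\omega}|\big),\qquad
f_i(p)=\min_{\omega\ne\chi_i}\frac{(\chi_i-\omega)(\Lambda)\,p+b_{i,\omega}}{\chi_i(\Lambda)}.
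\]
Then $r_i(s+1)\ge r_i(s)+\eta$, and $r_i(s)/R\to\chi_i(\Lambda)f_i(p)$ whenever $s/R\to p<0$. At times $s$ for which $u(T^sx)$ stays bounded, \eqref{e:triangular} gives
\begin{equation}\label{e:size}
|v_s^i|\asymp e^{\chi_i(\theta_s(x))}\max\big(e^{-r_i(s)},\,|w^{i,\chi_i}|\big).
\end{equation}

\smallskip
\emph{Step 3: the branching time.}
The function $f=\min_if_i$ is finite, piecewise linear and strictly increasing, and $f(0)>0$. So it vanishes at some $p_0<0$. Slightly to the left of $p_0$ choose a non-degenerate compact interval $J$ on which $p<f(p)<0$, and on which each $f_i$ is either identically equal to $f$ or everywhere larger. In the first case call $i$ \emph{active}.

More than half of the integers $s\in RJ$ have $T^sx\in X_0$. Let $i$ be active. The intervals $[r_i(s),r_i(s)+\eta)$, $s\in RJ\cap\bbZ$, are disjoint. They lie within $o(R)$ of the interval $R\chi_i(\Lambda)f(J)$, whose length is at most $B_0R|J|$. Call a level $r$ \emph{good} if both $z[r]_i$ and $\bar z[r]_i$ lie in $\Omega_i$. By the choice of $Z_1$, at most $(2\epsilon B_0/\eta+o(1))R|J|$ of these intervals contain no good level. Since $2d\epsilon B_0/\eta=1/5$, we can choose $s\in RJ$ with $T^sx\in X_0$, together with a good level $r_i^*\in[r_i(s),r_i(s)+\eta)$ for every active $i$.

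We may assume that $s/R\to p\in J$. Put $\ell_i=r_i^*-\chi_i(\theta_s(x))$. Since $f(p)<0$, \eqref{e:size} gives
\begin{align}
&|v_s^i|\asymp e^{-\ell_i},\qquad \ell_i/R\to\chi_i(\Lambda)(f(p)-p)>0&&(i\text{ active}),\label{e:active}\\
&\limsup R^{-1}\log|v_s^j|<-\chi_j(\Lambda)(f(p)-p)&&(j\text{ inactive}).\label{e:inactive}
\end{align}
For active $i$ let $t_i=n_i(x,r_i^*)$. Then $S^{t_i}z$ and $S^{t_i}\bar z$ lie in $\calK$, and $t_i/R\to f(p)<0$. For every $j$ we have $f_j(f(p))\ge f(f(p))>f(p)$. So \eqref{e:size} gives
\begin{equation}\label{e:close}
v_{t_i}\to0.
\end{equation}

\smallskip
\emph{Step 4: a new future.}
Choose $x'$ with law $m_{T^sx}$, and let $q_i=z[r_i^*]_i$. For active $i$ put $N_i=n_i(x',\ell_i)$ and $q_i'=(x',y_s)[\ell_i]_i$. By \eqref{e:resample} the law of $q_i'$ is $\kappa_{\ell_i}^{q_i}$, and likewise for $\bar z$. Consider the following requirements.
\begin{itemize}
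\item[(a)] The inequalities \eqref{e:E1} hold for the vector $v_s$.
\item[(b)] For every active $i$, both $q_i'$ and $(x',\bar y_s)[\ell_i]_i$ lie in $\calK_i$.
\item[(c)] For active $i\ne j$ with $\beta_{ij}(q_i)<\infty$, the identity in Lemma~\ref{L:dichotomy}(1) holds for $q_i$ and $q_i'$.
\item[(d)] For active $i\ne j$ with $\beta_{ij}(q_i)=\infty$, we have $|\chi_j(\theta_{N_i}(x'))-\ell_j|\ge R'$.
\end{itemize}
The first three fail with probability at most $1/4$, $1/5$ and $0$. Since $\ell_i\to\infty$, the last one fails with probability $o(1)$ if $R'$ tends to infinity slowly enough. So we can fix $x'$, with the same image in $X_-$ as $T^sx$, that satisfies all four.

Let $i$ be an active index for which $n=N_i$ is smallest. Let $I$ consist of $i$ and of the active $j\neq i$ with $\beta_{ij}(q_i)<\infty$. We may assume that $i$ and $I$ are constant along the sequence. The points
\[
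z'=S^n(x',y_s),\qquad \bar z'=S^n(x',\bar y_s)
\]
lie in $\calK$, and $\bar z'=\exp(v')z'$ with
\[
v'=\Ad\big(u(T^nx')^{-1}D_n(x')u(x')\big)v_s.
\]
By \eqref{e:backward}, the last step $\theta(T^{n-1}x')$ is bounded, $\theta_n(x')=n\Lambda+o(n)$, and $n/R\to f(p)-p$.

Put $e_j=e^{\chi_j(\theta_n(x'))}|v_s^j|$. By \eqref{e:active} and the minimality of $n$, we have $e_i\asymp1$, and $e_j=O(1)$ for all active $j$. For active $j\notin I$, requirement (d) then forces $e_j\to0$. For inactive $j$, \eqref{e:inactive} gives $e_j\to0$.

By (a), the $\fu_j$-component of $\Ad(D_n(x')u(x'))v_s^j$ has norm comparable to $e_j$. Its other components are $O(e_je^{-\eta n})$. The element $u(T^nx')$ is bounded and fixes $\fu$ pointwise. So we may assume that
\begin{equation}\label{e:limit}
v'\to v_\infty\in\bigoplus_{j\in I}\fu_j,\qquad v_\infty\ne0.
\end{equation}

\smallskip
\emph{Step 5: comparing the two branches.}
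Let $\psi$ be the automorphism of $U_I$ induced by $D_n(x')D_{t_i-s}(T^sx)^{-1}$. On $\fu_j$ it is an isometry multiplied by the exponential of
\[
\chi_j(\theta_n(x'))-\chi_j(\theta_{t_i-s}(T^sx)).
\]
For $j=i$ this is bounded, because both terms are $\ell_i+O(1)$. For the other $j\in I$ it equals $\beta_{ij}(q_i')-\beta_{ij}(q_i)$ by (c), and is bounded by (b). So we may assume that $\psi$ converges to an automorphism of $U_I$.

Since $\sigma_I$ is $\calF_0$-measurable, \eqref{e:equiv} gives
\[
\sigma_I(z')=\psi_*\sigma_I(S^{t_i}z),\qquad \sigma_I(\bar z')=\psi_*\sigma_I(S^{t_i}\bar z).
\]
All four points lie in $\calK$, so we may assume that they converge. By \eqref{e:close}, $S^{t_i}z$ and $S^{t_i}\bar z$ have the same limit. By \eqref{e:limit}, the limits of $z'$ and $\bar z'$ are points $z_\infty$ and $\exp(v_\infty)z_\infty$ of $\calK$. By continuity these two points have the same leafwise measure. Then \eqref{e:leaf} gives $\exp(v_\infty)\in Q_I(z_\infty)$, which contradicts $\calK\subset Z_0$.
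\end{proof}

\subsection{Proof of Proposition~\ref{P:drift}}
Take $I$ from Lemma~\ref{L:extra}, and write $Q=Q_I$. Then $Q(Sz)$ is the image of $Q(z)$ under $D(x)$. If $Q(z)$ were disconnected, the distance from the identity to the other components would tend to infinity along the forward orbit of $z$. By Poincar\'e recurrence, $Q(z)$ is connected for a.e. $z$. The group $Q(z)$ rescales $\sigma_I(z)$ by a character, and the norm of the derivative of this character tends to zero along the forward orbit. So the character is trivial for a.e. $z$.

By Lemma~\ref{L:leaf}, the conditional measure of $\nu_x$ given $Q(x,\cdot)$ is invariant under that group. Let $\mu_z$ be its $Q(z)$-ergodic component at $y$. Then $\nu_x=\int\mu_{(x,y)}\dd\nu_x(y)$. The map $z\mapsto\mu_z$ is $\calF_0$-measurable, and uniqueness of the two disintegrations gives $\mu_{Sz}=F(x)\mu_z$. By (R1), $\mu_z$ is the invariant measure on $L(z)y$ for a non-trivial $L(z)\in\calR(y)$.

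Let $p(z)\in\bigwedge\fh/\pm1$ be the generator of the top exterior power of $\operatorname{Lie}L(z)$ that gives $L(z)y$ volume one. Then $p(Sz)=F(x)p(z)$. By Lemma~\ref{L:linear}, $G$ fixes $p(z)$, so it normalizes $L(z)$. Thus $L(Sz)=L(z)$, and $L(z)$ is constant by ergodicity. \qed

\section{Recurrence}\label{s:rec}

In this section $F$ is the original integrable cocycle.

\subsection{A pathwise criterion}
Let $V$ be a representation of $G$ with $V_0=0$. We measure the smallness of $v\in V$ by
\[
t(v)=\min_\chi\frac{-\log|v_\chi|}{\chi(\Lambda)},\qquad t(0)=\infty.
\]
Let $\calD(z)\subset V\setminus\{0\}$ be an $\calF_0$-measurable family of sets, and put
\[
h_n=\sup\big(\{0\}\cup t(F_n(x)\calD(z))\big).
\]
Given $J$ and $R$, call a time $n$ \textbf{crowded} if $h_n>R$ and more than $J$ points of $F_n(x)\calD(z)$ satisfy $t\ge h_n-R$.

\begin{lemma}\label{L:foster}
For every $\delta>0$ there is $\delta'>0$ such that for every $J$ there is $R$ with the following property. For any initial law and any family $\calD$ with $h_0<\infty$, almost surely: if the crowded times have upper density at most $\delta'$, then the times with $h_n>3R$ have upper density at most $\delta$.
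\end{lemma}

\begin{proof}
There is $f\in L^1(X,m)$ with $|t(F(x)v)-t(v)|\le f(x)$ for all $v\ne0$. Let $f_N$ be its Birkhoff sums. Choose $b>0$ with $\int(f-b)^+\dd m\le\delta/4$, and put $\delta'=\delta/(6+12b)$. By \eqref{e:expand},
\[
p_N(x)=\sup_{v\ne0}m_x\{x':t(F_N(x')v)>t(v)-N/2\}
\]
tends to $0$ a.e. Choose $N$ with $J\int p_N\dd m\le\delta'$, and then $R\ge N$ with $m\{f_N>R/2\}\le\delta'$.

Call $n$ \emph{good} if three conditions hold: $n$ is not crowded; $f_N(T^nx)\le R/2$; and, in case $h_n>R$, the value of $t$ drops by at least $N/2$ in the next $N$ steps at each point with $t\ge h_n-R$. By \eqref{e:lln} and the ergodic theorem, the other times have upper density at most $3\delta'$.

Let $n$ be good. If $h_n>R$ then $h_{n+N}\le h_n-N/2$, and if $h_n\le R$ then $h_{n+N}\le2R$. So $g_n=\max(h_n,2R)$ satisfies $g_{n+N}\le g_n$, and $g_{n+N}\le g_n-N/2$ if $h_n>3R$. At all times
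\[
g_{n+N}-g_n\le Nb+\sum_{j<N}(f-b)^+(T^{n+j}x).
\]
The sums $\sum_{n<k}(g_{n+N}-g_n)$ are bounded below independently of $k$. Therefore the good times with $h_n>3R$ have upper density at most $2(3b\delta'+\delta/4)$. Adding $3\delta'$ gives $\delta$.
\end{proof}

\subsection{Non-escape of mass}\label{s:escape}

\begin{prop}\label{P:escape}
Let $\Delta$ be a lattice. For every $y\in Y$ and $\delta>0$ there is a compact set $Y_0\subset Y$ such that, for a.e. $x$, the times with $y_n\notin Y_0$ have upper density at most $\delta$.
\end{prop}

\begin{proof}
The assertion passes in both directions along proper $G$-equivariant maps, and it passes to products. We use the standard reduction, as in \cite{BQrec}. We may assume that $H$ is connected. Dividing $H$ by its largest amenable normal subgroup maps $Y$ properly onto a finite volume quotient of a semi-simple group with trivial center and no compact factors. A finite cover of this quotient is a product of irreducible ones. By Margulis' arithmeticity theorem, each factor either has rank one, or has a compact extension that maps properly to some $\SL_k(\bbR)/\SL_k(\bbZ)$. So it is enough to treat these two cases.

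\smallskip
\emph{The space of lattices.}
Regard $y$ as a lattice in $\bbR^k$. For non-zero $v\in\bigwedge\bbR^k$ and $t\ge0$ we have, uniformly,
\begin{equation}\label{e:average}
\int_K\log|\exp(t\Lambda)gv|\dd g=\max_\chi\big(\log|v_\chi|+t\chi(\Lambda)\big)+O(1),
\end{equation}
where $\chi=0$ is allowed. The upper bound is clear. For the lower bound use $|\exp(t\Lambda)gv|\ge e^{t\chi(\Lambda)}|\pi gv_\chi|$. As $v_\chi$ runs over unit vectors, the functions $g\mapsto\pi gv_\chi$ form a compact finite dimensional family of non-zero analytic functions on the connected group $K$. So the integrals of $\log|\pi gv_\chi|$ are bounded below.

Let $a$ be a large constant. For a primitive sublattice $W$ of rank $i$, let $v(W)$ be its Pl\"ucker vector multiplied by $e^{ai(k-i)}$, and put
\[
\varphi_t(W)=\max_\chi\big(\log|v(W)_\chi|+t\chi(\Lambda)\big).
\]
This vanishes for $i=0$ and $i=k$. The logarithm of the covolume is submodular in $W$, and hence so is its average in \eqref{e:average}. So for distinct primitive sublattices $W,W'$ of equal rank,
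\begin{equation}\label{e:submod}
\varphi_t(W\cap W')+\varphi_t(W+W')\le\varphi_t(W)+\varphi_t(W')-2a+O(1),
\end{equation}
where $W+W'$ denotes the primitive hull of the sum.

Let $\calD$ be the set of vectors $v(W)-v(W)_0$, where $W$ is a proper non-zero primitive sublattice of $y$ with $|v(W)_0|\le1$. For large $a$, all proper non-zero $W$ have $\varphi_0(W)>0$. Then $0\notin\calD$ and $h_0=0$. Moreover, $h_n$ is the supremum of $0$ and of those $t\ge0$ for which $\varphi_t(W)\le0$ for some proper non-zero primitive $W\subset y_n$.

Take $R$ from Lemma~\ref{L:foster} with $J=k$; it does not depend on $a$. At a crowded time, two distinct sublattices of $y_n$ of equal rank have $\varphi_t\le0$ at $t=h_n-R$. By \eqref{e:submod}, their intersection or their sum has $\varphi_t\le-a+O(1)$. For large $a$ this sublattice is proper and non-zero, and it has $\varphi_{h_n+1}\le0$. This is impossible, so there are no crowded times.

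By Lemma~\ref{L:foster}, $h_n\le3R$ outside a set of times of upper density at most $\delta$. At such times $\varphi_{3R+1}>0$ on all rank one primitive sublattices of $y_n$. Mahler's criterion then places $y_n$ in a fixed compact set.

\smallskip
\emph{Rank one.}
By the description of the cusps in \cite{GR}, there are a representation of $H$, a discrete $\Delta$-invariant set $\calD_0$ of non-zero vectors in it, and $\epsilon_0>0$, with two properties. Each translate $h\calD_0$ contains at most two vectors of norm less than $\epsilon_0$. A set of points $h\Delta$ is precompact if and only if the sets $h\calD_0$ stay uniformly away from zero.

For $y=h\Delta$ and small $\epsilon$ take $\calD=\{(v-v_0)/\epsilon:v\in h\calD_0,\ |v_0|\le\epsilon\}$. Then $h_0=0$, and with $J=2$ there are no crowded times. The bound $h_n\le3R$ again confines $y_n$ to a compact set.
\end{proof}

\subsection{Repulsion from homogeneous sets}\label{s:repel}
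Here $\Delta$ is any discrete subgroup. Let $\lambda\in\calE$ have $L$-homogeneous fibers, where $G$ normalizes $L$. Conjugation by $G$ preserves the Haar measure of $L$. So by ergodicity the number and the volumes of the $L$-orbits in $Y_\lambda(x)$ are constant.

Choose a $G$-invariant decomposition $\fh=V\oplus\fc'\oplus\fl$, with $V_0=0$, $\fc'\subset\fc$ and $\fl=\operatorname{Lie}L$. Choose a small open ball $B_\lambda\subset\fc'$ around $0$ and a small open neighborhood $O$ of the identity in $L$. After rescaling the norm on $V$, we may assume that
\[
(v,c,l)\mapsto\exp(v)\exp(c)l
\]
is injective and open on $\{t>0\}\times B_\lambda\times O$. Call $(v,c)\in V\times B_\lambda$ a \textbf{displacement} of $(x,y)$ if $y\in\exp(v)\exp(c)Y_\lambda(x)$. The displacements of $S(x,y)$ are then the pairs $(\Ad F(x)v,c)$.

\begin{lemma}\label{L:sheets}
For every compact $Y_0\subset Y$ there is $J$ such that, for a.e. $x$ and all $y\in Y_0$, the point $(x,y)$ has at most $J$ displacements with $t(v)>0$.
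\end{lemma}

\begin{proof}
Each such displacement gives a plaque $O^{-1}\exp(-c)\exp(-v)y$ in $Y_\lambda(x)$. The plaques lie in a fixed compact set, so their $\nu_x$-masses are bounded below. The elements $l^{-1}\exp(-c)\exp(-v)$ are distinct and lie in a fixed compact subset of $H$. Boundedly many elements of this subset can send $y\in Y_0$ to the same point. So the plaques overlap with bounded multiplicity, and their number is bounded.
\end{proof}

Let $\Theta_\lambda(R)$ be the set of points of $Z$ that have a displacement with $R<t(v)<\infty$. Let $\Theta_\lambda(\infty)$ be the set of points that have a displacement with $v=0$. For $R>0$, the fiber of $\Theta_\lambda(R)\cup\Theta_\lambda(\infty)$ over $x$ has the form $\Omega Y_\lambda(x)$, where $\Omega$ is an open neighborhood of the identity in $H$ that does not depend on $x$.

\begin{prop}\label{P:repel}
For every $\delta>0$ there is $\delta'>0$ such that for every compact $Y_0\subset Y$ there is $R>0$ with the following property. For any initial law, almost surely: if the times with $y_n\notin Y_0$ have upper density at most $\delta'$, then the times with $S^nz\in\Theta_\lambda(R)$ have upper density at most $\delta$.
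\end{prop}

\begin{proof}
Let $\calD(z)$ be the set of non-zero vectors $v$ that occur in displacements of $z$. By Lemma~\ref{L:sheets} we have $h_0<\infty$, and for a suitable $J$ no time with $y_n\in Y_0$ is crowded. Apply Lemma~\ref{L:foster}.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

The proofs proceed in the following order.
\begin{itemize}
\item The drift and an induction on $\dim H$ classify the measures in $\calE$.
\item Repulsion shows that each of them is isolated, up to the action of $C$, among those of the same dimension. This gives countability.
\item Repulsion from countably many sets identifies the limit of each trajectory.
\item The Apafi condition shows that this limit is constant.
\end{itemize}

\subsection{Proof of Theorem~\ref{T:B} -- measure classification}
We argue by induction on $\dim H$. The function $\nu_x(Cy)$ is $S$-invariant, hence constant.

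Suppose first that it is positive, as it is when $\dim H=0$. The group $C$ acts on $Z$ and commutes with $S$. Let $C_\lambda$ be the stabilizer of $\lambda$ in $C$, and let $L$ be its identity component. If $z$ and $cz$ are both generic points for $\lambda$, then $c\in C_\lambda$. Hence $\nu_x(C_\lambda y)=\nu_x(Cy)>0$ almost everywhere. The group $C_\lambda$ preserves $\nu_x$ and has countably many components, so $\nu_x(Ly)>0$. This mass is $S$-invariant, hence constant. So $\nu_x$ is $L$-invariant and is carried by finitely many $L$-orbits of equal mass. The group $G$ centralizes $L$, and we are done.

Suppose now that $\nu_x(Cy)=0$. Let $L$ be given by Proposition~\ref{P:drift}, and let $H_1$ be the identity component of its normalizer. It contains the image of $G$. We have $L\in\calR(h\Delta)$ if and only if $h^{-1}Lh\in\calR(e\Delta)$. So by (R3) the points $y$ with $L\in\calR(y)$ form countably many $H_1$-orbits. By ergodicity, one such orbit $H_1y_0\simeq H_1/\Delta_1$ carries almost all the measures $\nu_x$.

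The orbit $Ly_0$ is closed, so $\Delta'=L\Delta_1/L$ is discrete in $H'=H_1/L$. The image of $\lambda$ on $X\times H'/\Delta'$ is ergodic and past oriented. By induction its fibers are $L'$-homogeneous, for some $L'<H'$ normalized by $G$. An $L$-invariant probability measure on $H_1/\Delta_1$ is determined by its image on $H'/\Delta'$. Hence $\nu_x$ is invariant under the preimage of $L'$ in $H_1$, and it is carried by finitely many orbits of this group, all of the same mass. The preimage is closed, connected and normalized by $G$. \qed

\medskip
We write $Y_\lambda=\{(x,y):y\in Y_\lambda(x)\}$.

\begin{lemma}\label{L:dimension}
Let $\lambda,\lambda'\in\calE$ with $\lambda'(Y_\lambda)>0$. Then $\dim\lambda'\le\dim\lambda$, with equality only if $\lambda'=\lambda$.
\end{lemma}

\begin{proof}
By ergodicity $Y_{\lambda'}(x)\subset Y_\lambda(x)$ for a.e. $x$. Comparing tangent spaces shows that the group of $\lambda'$ is contained in that of $\lambda$. If the groups are equal then $\lambda'\ll\lambda$, and so $\lambda'=\lambda$.
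\end{proof}

\subsection{Proof of Theorem~\ref{T:C} -- equidistribution}\label{s:C}
\emph{Countability.}
Fix a Polish topology on $X$, and give $\calE$ the weak topology. It is separable and metrizable. Let $\lambda_j\to\lambda$ in $\calE$, with $\dim\lambda_j=\dim\lambda$. We claim that $\lambda_j\in\exp(B_\lambda)\lambda$ for large $j$.

Take $\delta=1/2$ in Proposition~\ref{P:repel}. A convergent sequence is tight, so there is a compact $Y_0$ with $\lambda_j\{y\notin Y_0\}\le\delta'$ for all $j$. Apply the proposition with $\lambda_j$ as initial law. By the ergodic theorem, $\lambda_j(\Theta_\lambda(R))\le1/2$, with $R$ independent of $j$.

By Lusin's theorem, $x\mapsto Y_\lambda(x)$ is continuous for the Fell topology on a closed set $X_1$ with $m(X_1)>3/4$. The union of $\Theta_\lambda(R)\cup\Theta_\lambda(\infty)$ with $(X\setminus X_1)\times Y$ is open and has full $\lambda$-measure. It follows that $\lambda_j(\Theta_\lambda(\infty))>0$ for large $j$. The set
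\[
\Xi_\lambda(x,y)=\{c\in B_\lambda:y\in\exp(c)Y_\lambda(x)\}
\]
is finite by Lemma~\ref{L:sheets}, and it is constant along $S$-orbits. So it is $\lambda_j$-a.e. constant and non-empty. For $c$ in it, Lemma~\ref{L:dimension} gives $\lambda_j=\exp(c)\lambda$. This proves the claim.

By the Lindel\"of property, applied in each dimension, there is a countable family $(\lambda_i)$ with
\begin{equation}\label{e:cover}
\calE=\bigcup_i\exp(B_{\lambda_i})\lambda_i.
\end{equation}
This proves part (1).

Choose one measure $\lambda$ in each $C$-orbit. Its stabilizer in $C$ is separable, so it preserves $\nu_x$ for all $x$ in a conull set. We may therefore put $Y_{c\lambda}(x)=cY_\lambda(x)$. After discarding a $T$-invariant null set, all the sets $Y_\lambda(x)$, $\lambda\in\calE$, are defined, equivariant, and determined by the image of $x$ in $X_-$.

\smallskip
\emph{Limit points.}
Fix a countable dense subset of $L^1(X,m)$ consisting of bounded functions $\varphi$, each measurable with respect to some $\calP_k$. Refine the Polish topology of $X$ so that $T$, $F$, the maps $x\mapsto Y_{\lambda_i}(x)$, and all the functions $\varphi$ and $\bbE(\varphi\mid\calP)$ are continuous. Then every set $Y_\lambda$ is closed in $Z$, and the sets $\Theta_{\lambda_i}(R)\cup\Theta_{\lambda_i}(\infty)$ are open.

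Fix $y$ and a typical $x$. By the ergodic theorem and Proposition~\ref{P:escape}, the measures $\frac1N\sum_{n<N}\delta_{S^n(x,y)}$ are tight. Let $\bar\lambda$ be a limit point. It is $S$-invariant and projects to $m$. Applying \eqref{e:lln} to $\xi_n=\varphi(T^nx)\psi(y_n)$ gives \eqref{e:past}. So $\bar\lambda$ is past oriented, and by Lemma~\ref{L:components} almost all its ergodic components lie in $\calE$.

Fix $i$, and let $Z_i$ be the closed set $\bigcup_c\exp(c)Y_{\lambda_i}$, where $c$ runs over the finite set $\Xi_{\lambda_i}(x,y)$. If the trajectory meets $\Theta_{\lambda_i}(\infty)$, it lies in $Z_i$. So it can visit the open set
\[
\big(\Theta_{\lambda_i}(R)\cup\Theta_{\lambda_i}(\infty)\big)\setminus Z_i
\]
only when it visits $\Theta_{\lambda_i}(R)$. By Propositions~\ref{P:escape} and \ref{P:repel}, the $\bar\lambda$-measure of this open set tends to $0$ as $R\to\infty$. Hence $\bar\lambda(\Theta_{\lambda_i}(\infty)\setminus Z_i)=0$.

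It follows that almost every component of $\bar\lambda$ that lies in $\exp(B_{\lambda_i})\lambda_i$ is carried by $Z_i$. By Lemma~\ref{L:dimension} it equals $\exp(c)\lambda_i$ for some $c\in\Xi_{\lambda_i}(x,y)$. In view of \eqref{e:cover}, almost every component of $\bar\lambda$ belongs to
\[
\calE(x,y)=\{\lambda\in\calE:y\in Y_\lambda(x)\}.
\]
This set is countable, by \eqref{e:cover} and the finiteness of the sets $\Xi_{\lambda_i}(x,y)$.

Conversely, if $\lambda\in\calE(x,y)$ then the trajectory stays in the closed set $Y_\lambda$, so $\bar\lambda(Y_\lambda)=1$. Thus almost every component $\lambda'$ of $\bar\lambda$ lies in $\calE(x,y)$ and is carried by $Y_\lambda$ for all $\lambda\in\calE(x,y)$. By Lemma~\ref{L:dimension}, $\lambda'$ is the unique element of least dimension in $\calE(x,y)$. Call it $\lambda^{x,y}$. Every limit point equals $\lambda^{x,y}$, so the empirical measures converge to it.

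The products $\varphi\psi$ span a dense subspace of $L^1(X,C_0(Y))$. The ergodic theorem on $X$, applied to the norm of the error, extends the convergence to every $\Phi$ in this space. \qed

\medskip
The map $x\mapsto\lambda^{x,y}$ is measurable, being a limit. On a conull set it is determined by the image of $x$ in $X_-$. So it is $\calP$-measurable.

\subsection{Proof of Theorem~\ref{T:A} -- Apafic Gregs}
By Proposition~\ref{P:apafic}, Theorem~\ref{T:C} applies. Consider the map
\[
X\times\Gamma\to\calE,\qquad(x,g)\mapsto\lambda^{x,\rho(g)^{-1}y}.
\]
It is the limit distribution of the sequence $(T^nx,\rho(\gamma_n)y)$, so it is shift invariant. It is $\calP$-measurable in $x$, so it factors through $E_-$.

An $S$-invariant measure is determined by the integrals of functions of $w(x),\dots,w(T^kx)$ and $y$, for $k\ge0$. The averages of these functions along the trajectory depend only on $(\gamma_n)_{n\ge0}$. So the map also factors through $E_+$. By the Apafi condition it is essentially constant. Denote its value by $\lambda$.

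Since $\Gamma$ is countable, $Y_\lambda(x)$ contains $\overline{\rho(\Gamma)y}$ for a.e. $x$. On the other hand $\lambda$ is carried by $X\times\overline{\rho(\Gamma)y}$, which contains the trajectory. Hence $Y_\lambda(x)=\overline{\rho(\Gamma)y}$. An $L$-homogeneous measure is determined by its support, so $\nu_x$ is a constant $\nu^y$. It is $\Gamma$-invariant, because $\rho(\Gamma)$ normalizes $L$ and preserves the support. \qed

\section{Examples -- proofs of Theorems~\ref{T:geo} and \ref{T:horo}}\label{s:examples}

\subsection{Proof of Theorem~\ref{T:geo}}
By \cite[Theorem 8.1]{BF} and its proof, the geodesic flow with a Gibbs measure has a cross section $X$, with a lift $x\mapsto\wh x\in T^1\wt\Sigma$ and return time $r$, for which the equation
\[
\wh{Tx}=w(x)\phi^{r(x)}\wh x
\]
defines an Apafic Greg on $\pi_1(\Sigma)$. The word length of $w(x)$ is $O(1+r(x))$, so $\rho\circ w$ is integrable. The return map of the lifted flow to the set of points $[\wh x,y']$ is $S$.

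For a compactly supported continuous function $\psi$ on the flat bundle, apply Theorem~\ref{T:A} to
\[
\Phi(x,y')=\int_0^{r(x)}\psi(\phi^t[\wh x,y'])\dd t,
\]
and apply the ergodic theorem to $r$. This gives the conclusion for the orbit of $[\wh x,\rho(\gamma)y]$, for all $\gamma$ and a.e. $x$. For $\wt\mu$-a.e. $v$, the point $[v,y]$ lies on one of these orbits. \qed

\subsection{Proof of Theorem~\ref{T:horo}}
Let $X=\{0,\dots,b-1\}^\bbZ$ carry the natural extension $m$ of $\mu$, and let $\calP$ be generated by the negative coordinates. Put
\[
s(x)=\sum_{j\ge0}x_jb^{-j-1},\qquad s_n(x)=\sum_{j=0}^{n-1}x_jb^{-j-1},\qquad a=a_{\log b},\qquad F(x)=u_{x_0}a.
\]
Then
\begin{equation}\label{e:digits}
F_n(x)=a^nu_{s_n(x)}=u_{s(T^nx)}^{-1}\,a^nu_{s(x)}.
\end{equation}
As the entropy is positive, the measures $m_x$ have no atoms. A non-zero vector $v$ in an irreducible representation lies in $V^<(x)$ only if $s(x)$ is a root of the non-zero polynomial $s\mapsto\pi u_sv$. So $F$ is unpredictable, and Theorem~\ref{T:C} applies. Let $L_x$ be the group of $\lambda^{x,y}$, with Lie algebra $\fl_x$. Denote by $\fg\subset\fh$ the image of the Lie algebra of $G$.

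We claim that $\fg\subset\fl_x$ almost surely. Suppose not. By \eqref{e:cover}, on a set of positive measure we have $\lambda^{x,y}=\exp(c(x))\lambda$, where $c(x)\in B_\lambda$ and $\lambda$ is a fixed measure whose Lie algebra $\fl$ does not contain $\fg$. Then $\fg\cap\fl=0$. We may assume that in all such cases the complement $V$ of \S\ref{s:repel} was chosen to contain $\fg$.

Let $L'_x$ be the connected subgroup generated by $[\fg,\fl_x]$. Since $\fl_x=[\fg,\fl_x]\oplus(\fl_x\cap\fc)$, it is normal in $L_x$, and $L_x\subset CL_x'$. The space $[\fg,\fl_x]$ is spanned by $G$-translates of vectors of non-zero weight, and these are $\operatorname{ad}$-nilpotent. By (R2), $\overline{L_x'y}=L''_xy$ for some $L_x''\in\calR(y)$ with $L_x'<L_x''<L_x$. Hence $[\fg,\fl_x]=[\fg,\operatorname{Lie}L_x'']$, and by (R3) the group $L'_x$ takes countably many values. So there are a set $X_1$ of positive measure, a group $L'$ and a compact set $B_C\subset C$ such that for $x\in X_1$:
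\begin{itemize}
\item $L'_x=L'$, and $L_xy$ is a component of $\exp(c(x))Y_\lambda(x)$;
\item the invariant probability measure on $L_xy$ gives $B_CL'y$ mass greater than $1/2$.
\end{itemize}

Choose a compact $Y_0\subset Y$ such that, outside a set of $x$ of measure less than $m(X_1)$, each component of $Y_\lambda(x)$ has more than half of its mass in $Y_0$. For each $n$ there is such an $x$ with $T^nx\in X_1$. Then $F_n(x)^{-1}B_CL'y$ meets $\exp(c(T^nx))Y_0$. By \eqref{e:digits}, there are therefore points $y^*_n\in L'y$ such that $a^{-n}y_n^*$ stays in a fixed compact set.

For every $x'$ with $T^nx'\in X_1$ we have
\[
u_{-s_n(x')}a^{-n}y_n^*=F_n(x')^{-1}y_n^*\in\exp(B_\lambda)Y_\lambda(x').
\]
For $m_x$-a.e. $x'$, the set on the right is $\exp(B_\lambda)Y_\lambda(x)$. Cover $[0,1]$ by finitely many short intervals. Since $\fg\subset V$, distinct values of $s_n(x')$ in one interval give distinct displacements, with $t(v)>0$, of a single point $(x,y')$ with $y'$ in a fixed compact set. By Lemma~\ref{L:sheets}, the function $s_n$ takes $m_x$-essentially at most $J$ values on $T^{-n}X_1$, with $J$ independent of $n$. As $m_x$ has no atoms, $m_x(T^{-n}X_1)\to0$. Integrating gives $m(X_1)=0$, a contradiction. This proves the claim.

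By the claim, the closed orbit $L_xy$ contains $Gy$, and with it the trajectory. So $\lambda^{x,y}=m\times\nu$, where $\nu$ is the invariant measure on $L_xy$, and $L_xy=\overline{Gy}$. For $\psi\in C_c(Y)$ apply Theorem~\ref{T:C} to
\[
\Phi(x,y')=\frac1{\log b}\int_0^{\log b}\psi(a_tu_{s(x)}y')\dd t.
\]
By \eqref{e:digits}, its Birkhoff averages are the averages of $\psi$ along the ray $a_tu_{s(x)}y$. Its integral is $\int\psi\dd\nu$, because $\nu$ is $G$-invariant. \qed

\end{document}
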